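\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
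\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Arithmetic monodromy of orbit closures]{Arithmeticity of the Monodromy of Higher Rank Orbit Closures of Translation Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the monodromy group of the tangent bundle of a $\GL_2^+(\R)$-orbit closure in a stratum of translation surfaces is arithmetic whenever the orbit closure has rank at least two. There is no restriction on the field of definition.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the monodromy of orbit closures of translation surfaces. We begin with the setting. Let $S$ be a closed oriented surface and $\Sigma\subset S$ a finite set. A stratum of abelian differentials with zero set $\Sigma$ has local coordinates in $H^1(S,\Sigma;\C)$, given by periods, and it carries an action of $\GL_2^+(\R)$. By the theorems of Eskin, Mirzakhani and Mohammadi (\cite{EM}, \cite{EMM}), every orbit closure $\M$ is an \emph{affine invariant submanifold}. This means that $\M$ is closed and immersed, and that each local branch is an open subset of $T\otimes\C$ for a real subspace $T\subset H^1(S,\Sigma;\R)$.

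Let $p:H^1(S,\Sigma)\to H^1(S)$ be the natural map and put $V=p(T)$. The cup product is non-degenerate on $V$, and $k=\frac12\dim V$ is called the \emph{rank} of $\M$. The smallest field $K\subset\R$ over which $T$ is defined is a number field, the \emph{field of definition} of $\M$. We use the letters $T$ and $V$ also for the corresponding $K$-vector spaces.

The fundamental group of $\M$ acts on $T$ and on $V$ and preserves $\mathcal O_K$-lattices in both. Its image $\Gamma\subset\Sp(V)$ is the \emph{monodromy group} of $\M$. It is \emph{arithmetic} if it has finite index in the stabiliser of such a lattice, that is, if it is commensurable with $\Sp_{2k}(\mathcal O_K)$. Filip \cite{F2} proved that $\Gamma$ is Zariski dense in $\Sp(V)$; see also Eskin, Filip and Wright \cite{EFW}.

The next problem is to decide whether $\Gamma$ is arithmetic or thin. This is the question of Griffiths and Schmid \cite{GS}, taken up by Sarnak \cite{Sa}, for these families of curves. It is also the strong form, for orbit closures, of Zorich's conjecture \cite{Zo} on the monodromy of strata. The answer is known when $\M$ is a component of a stratum: $\Gamma$ is then arithmetic, by work of A'Campo \cite{AC}, Avila, Matheus and Yoccoz \cite{AMY}, and Guti\'errez-Romo \cite{GR}; see also Calderon and Salter \cite{CS}. For strata of quadratic differentials, finite index is known in some families \cite{GR2} and Zariski density in general \cite{BDGGS}. On the other hand, a Teichm\"uller curve with $K\neq\Q$ has rank one and thin monodromy. We know of no general result in higher rank, and of no higher rank case with $K\neq\Q$ in which the question has been decided.

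We show that thinness occurs only in rank one.

\begin{theorem}\label{mainth}
Let $\M$ be an affine invariant submanifold of rank $k\geq2$, with field of definition $K$. Then its monodromy group $\Gamma$ is commensurable with $\Sp_{2k}(\mathcal O_K)$.

Moreover, the monodromy group on $T$ is an arithmetic subgroup of $\Hom(V,R)\rtimes\Sp(V)$, where $R=T\cap\ker p$.
\end{theorem}

The idea of the proof comes from the work of Singh and Venkataramana \cite{SV} on hypergeometric groups. They consider three transvections whose centres span a three dimensional space. This space has a null line, so the three transvections lie in a parabolic subgroup. A word in them which is trivial in the Levi quotient $\SL_2$ lies in the unipotent radical, and one such non-trivial word forces a Zariski dense subgroup of $\Sp_{2k}(\Z)$ to be arithmetic.

When $K=\Q$, Dehn twists in cylinders supply such a word at once. When $K\neq\Q$ there are two difficulties. Two commuting transvections have images in $\SL_2(K)$ whose parameters need not be rationally proportional, so there may be no relation between them. And the unipotent elements that one does find might all be defined over a proper subfield of $K$. The following criterion deals with both points.

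Let $P\subset V$ be an isotropic plane. We say that a transvection with centre $Kz$ \emph{crosses} $P$ if $z\notin P^\perp$. Its \emph{axis} is then the line $P\cap z^\perp$, which is the null line of $P+Kz$. We identify $\Sym^2P$ with the space of elements of $\mathfrak{sp}(V)$ whose image lies in $P$.

\begin{theorem}\label{criterion}
Let $V$ be a symplectic space of dimension at least $4$ over a number field $K$. Let $\Gamma\subset\Sp(V)$ preserve an $\mathcal O_K$-lattice and be Zariski dense in the $K$-group $\Sp(V)$. Suppose that an isotropic plane $P$ has the following two properties.
\begin{itemize}
\item[(a)] Infinitely many lines in $P$ are both the centre of a transvection in $\Gamma$ and the axis of a transvection in $\Gamma$ crossing $P$.
\item[(b)] The group $\Gamma$ contains transvections $1+Z_1,\dots,1+Z_m$ crossing $P$, and an element $1+A$ with $A\in\Sym^2P$, such that the coefficients of the characteristic polynomial of $A(Z_1+\dots+Z_m)$ on $P$ generate $K$. Each axis is either the centre of a transvection in $\Gamma$, or an eigenline of an element of $\Gamma$ which preserves $P$ and is not scalar on $P$.
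\end{itemize}
Then $\Gamma$ is arithmetic.
\end{theorem}

In Section \ref{rational} we recall what we need about cylinders and treat the case $K=\Q$, which shows the mechanism in its simplest form. Theorem \ref{criterion} is proved in Section \ref{criterionproof}. In Section \ref{mainthproof} we check its hypotheses. Infinitely many centres in one plane are obtained by repeatedly pushing the heights of a class of cylinders past zero, while keeping some very short saddle connections horizontal. The field $K$ is recovered from the simplicity of a Perron--Frobenius eigenvalue.

Theorem \ref{mainth} applies to the loci of orientation double covers of quadratic differentials, and gives the following.

\begin{corollary}
Consider a connected component of a stratum of quadratic differentials of genus $g$ which are not squares and have $m$ singularities of odd order. If $2g+m\geq6$, then the monodromy on the anti-invariant cohomology of the orientation double cover is an arithmetic subgroup of $\Sp_{2g+m-2}(\Q)$.
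\end{corollary}

It also applies to the exceptional examples, some of which are defined over real quadratic fields.

\begin{corollary}
The gothic locus of \cite{MMW} and the rank two loci of \cite{EMMW} have arithmetic monodromy.
\end{corollary}

\begin{remark}
The criterion of \cite{SV} has been applied to the Veech groups of particular square-tiled surfaces by Hubert and Matheus \cite{HM} and by Bonnafoux et al.\ \cite{BK}. Those papers concern a different summand of the cohomology, over orbit closures of rank one.

Several of our tools are borrowed. The use of horocycle orbit closures to find cylinders is due to Wright \cite{W2}. Pushing heights past zero is the ``overcollapse'' of Apisa and Wright \cite{AW}, and is close to the imaginary rel flow studied by Hooper and Weiss \cite{HW}. Simple leading eigenvalues are used to identify trace fields in \cite{Mc} and \cite{W1}. Lemma \ref{fullplane} is a variant of a theorem of Venkataramana \cite{Ve}.
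\end{remark}

\section{Proof of Arithmeticity in the Special Case $K=\Q$}\label{rational}

\subsection{Notation and known results}
We work with marked translation surfaces and with mapping classes fixing $\Sigma$ pointwise. Labelling the zeros changes the monodromy only by finite index. The periods of a marked surface $X$ are written $\Re X+i\Im X$.

The preimage of $\M$ among marked surfaces is a locally finite union of translates, under mapping classes, of a closed set $\tM$. This set is a connected component of the set of marked surfaces with periods in $T\otimes\C$. In particular, \emph{a path which starts in $\tM$ and has periods in $T\otimes\C$ stays in $\tM$.} Let $\Lambda$ be the group of mapping classes preserving $\tM$. Then $\Gamma$ is the image of $\Lambda$ in $\Sp(V)$, and $\Lambda$ acts trivially on $R$.

Let $\la\,,\ra$ be the cup product, pulled back to $H^1(S,\Sigma)$ and normalised so that $\la\Re X,\Im X\ra$ is the area of $X$. An oriented simple closed curve $\gamma$ in $S\setminus\Sigma$ has a dual class $\gamma^*\in H^1(S,\Sigma;\Z)$, given by intersection with $\gamma$, and $\la v,\gamma^*\ra=v(\gamma)$.

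A surface is \emph{horizontally periodic} if it is the closure of the union of its horizontal cylinders. Let $X\in\tM$ be such a surface. We index its horizontal cylinders by $a$, and write $\gamma_a$, $c_a$, $h_a$ for their core curves, circumferences and heights. The $\gamma_a^*$ are linearly independent and $\Im X=\sum h_a\gamma_a^*$. The \emph{twist space} is
\[
\Tw(X)=T\cap\sum_a\R\gamma_a^* .
\]
It is the annihilator in $T$ of the horizontal saddle connections. It is isotropic and defined over $K$.

Suppose that $u\in T$ is positive on all horizontal saddle connections and that $v\in\Tw(X)$ has positive coefficients. Gluing cylinders in the same pattern as in $X$ gives a surface $X(u,v)\in\tM$ with periods $u+iv$.

Two cylinders belong to the same \emph{class} if their core curves define proportional linear forms on $T$. For a class $\cC$ put $\sigma_\cC=\sum_{a\in\cC}h_a\gamma_a^*$. On $T$, the linear form $\la\,\cdot\,,\sigma_\cC\ra$ is a positive multiple of evaluation on $\gamma_a$, for each $a\in\cC$.

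We use the following results.
\begin{itemize}
\item[(R1)] The form is non-degenerate on $V$ \cite{AEM}. The field $K$ is a number field, and the conjugates $V^\rho\subset H^1(S;\C)$, for the embeddings $\rho:K\to\C$, form a direct sum \cite[Theorems 1.1 and 1.5]{W1}.
\item[(R2)] The group $\Gamma$ is Zariski dense in $\Sp(V)$ (\cite{F2}, \cite{EFW}).
\item[(R3)] $\M$ is an algebraic subvariety of the stratum \cite{F1}.
\item[(R4)] For every class $\cC$ we have $\sigma_\cC\in T$. Some horizontally periodic surface in $\M$ has at least $k$ classes \cite[Theorems 5.1 and 1.10]{W2}.
\item[(R5)] The closure of every orbit of the horocycle flow $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ contains a horizontally periodic surface \cite{SW}.
\item[(R6)] On a connected translation surface without vertical saddle connections, every infinite vertical ray is dense \cite{Ke}.
\end{itemize}

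\begin{lemma}\label{twist}
For every class $\cC$ there are positive integers $n_a$ such that, with
\[
N(v)=\sum_{a\in\cC}n_a\,v(\gamma_a)\,\gamma_a^*,
\]
the map $1+N$ is the action of an element of $\Lambda$. It induces a transvection of $V$ whose centre is spanned by $p(\sigma_\cC)$. The vector $\sigma_\cC$ lies in the real span of the lines $N(T)$, for the various choices of $N$.
\end{lemma}

\begin{proof}
The classes and the $\sigma_\cC$ do not depend on $\Re X$. So we may assume that $\Re X$ lies in no translate of $T$ other than $T$. Then $\tM$ is the only translate of $\tM$ which meets a small neighbourhood of $X$.

For $\theta\in\R^\cC$, let $X_\theta$ be obtained by twisting the cylinder $a$ by $\theta_ac_a$. Its image in the stratum depends only on $\theta$ modulo $\Z^\cC$. By (R4), this image lies in $\M$ when $\theta$ is a multiple of $(h_a/c_a)$. As $\M$ is closed, the same holds for all $\theta$ in the smallest rational subspace $\Theta$ containing $(h_a/c_a)$. Taking $\theta$ small, we get $\sum\theta_ac_a\gamma_a^*\in T$ for all $\theta\in\Theta$.

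The space $\Theta$ is spanned by positive integer vectors $n$. For such a vector put $\eta=\sum n_ac_a\gamma_a^*\in T$. For $v\in T$ the ratio $v(\gamma_a)/c_a$ is independent of $a\in\cC$, so $N(T)=\R\eta$. The multitwist which carries $X$ to $X_n\in\tM$ acts by $1+N$. It preserves $T$, hence $\tM$. Finally, $\eta$ and $\sigma_\cC$ define proportional non-zero linear forms on $V$, so $p(\eta)$ and $p(\sigma_\cC)$ are proportional.
\end{proof}

We call any such $N$ a \emph{twist} of $\cC$.

\subsection{The case $K=\Q$}
Theorem 1.2 of \cite{SV} says the following. Let $\Gamma$ be a Zariski dense subgroup of an integral symplectic group. Suppose that $\Gamma$ contains three transvections whose centres span a three dimensional space $W$ on which the form is non-zero, and that their restrictions to $W$ generate a group containing a non-trivial element of the unipotent radical of $\Sp(W)$. Then $\Gamma$ has finite index.

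Assume that $K=\Q$ and $k\geq2$. By (R4) and Lemma \ref{twist}, $\Gamma$ contains transvections $C_1,C_2$ whose centres $\Q x,\Q y$ are distinct and orthogonal. By (R2), some conjugate $C_3$ of $C_1$ has a centre $\Q z$ orthogonal to neither $x$ nor $y$. The null line $\Q e$ of $W=\Q x+\Q y+\Q z$ lies in $\Q x+\Q y$. Hence $C_1$ and $C_2$ induce transvections of $W/\Q e$ with the same centre.

Their parameters are rational, so $C_1^aC_2^b$ acts trivially on $W/\Q e$ for some non-zero integers $a,b$. This element moves $z$, because $x$ and $y$ are independent. It is therefore a non-trivial element of the unipotent radical, and $\Gamma$ is arithmetic.

It is the choice of $a$ and $b$ that is no longer possible when $K\neq\Q$. The rest of the paper treats all $K$ at once.

\section{Proof of Theorem \ref{criterion}}\label{criterionproof}

For $u,v\in V$ let $uv\in\mathfrak{sp}(V)$ be the map $t\mapsto\la t,u\ra v+\la t,v\ra u$. Then $g(uv)g^{-1}=(gu)(gv)$ for $g\in\Sp(V)$, and the transvections are the maps $1+\beta z^2$ with $\beta z^2\neq0$.

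Let $\cN$ be the set of nilpotent $Y\in\mathfrak{sp}(V)$ such that $\exp(mY)\in\Gamma$ for some integer $m\geq1$. It is invariant under $\Gamma$. By Malcev's theory, its intersection with the Lie algebra of any unipotent subgroup is a Lie algebra over $\Q$.

\subsection{A plane of transvections}

\begin{lemma}\label{fullplane}
If $\Sym^2P\subset\cN$, then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
For $e\neq0$, the elements $ew$ with $w\in e^\perp$ form a Heisenberg Lie algebra $\mathfrak u_e$ with centre $Ke^2$. Hence
\[
N_e=\{w\in e^\perp: K\cdot ew\subset\cN\}
\]
is a $K$-subspace. Fix $e\in P\setminus\{0\}$, so that $N_e\supset P$.

Let $g\in\Gamma$ be such that $f=ge$ is not orthogonal to $e$, and let $w\in N_f\cap e^\perp$. Conjugating $K\cdot fw$ by a transvection with centre $Ke$, we find that $K\cdot(f+ce)w\subset\cN$ for some $c\neq0$. Both spaces lie in $\mathfrak u_w$. Taking differences and brackets there gives
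\begin{equation}\label{transfer}
w\in N_e\quad\text{and}\quad Kw^2\subset\cN .
\end{equation}

Now fix $w_0\in P\setminus Ke$ and put
\[
q(g)=\la ge,e\ra gw_0-\la gw_0,e\ra ge .
\]
By \eqref{transfer}, $q(g)\in N_e$ whenever $g\in\Gamma$ and $\la ge,e\ra\neq0$. By Zariski density, $q(g)\in N_e$ for all $g\in\Sp(V)$. If $\la ge,e\ra\neq0$, then $q(g)$ is non-zero and orthogonal to $ge$, so it is not in $Ke$. Also $q(hg)=hq(g)$ when $he=e$, and such elements $h$ act transitively on $e^\perp\setminus Ke$. Thus $N_e=e^\perp$, and likewise $N_f=f^\perp$.

By \eqref{transfer}, $Kw^2\subset\cN$ for every $w\in e^\perp\cap f^\perp$. So $K\cdot ww'\subset\cN$ for any two mutually orthogonal vectors in this space. Complete $e$ and a multiple of $f$ to a symplectic basis. We have shown that $\Gamma$ contains a finite index subgroup of the $\mathcal O_K$-points of every root group. By a theorem of Tits \cite{Ti}, such subgroups generate a subgroup of finite index in $\Sp_{2k}(\mathcal O_K)$, where $2k=\dim V\geq4$.
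\end{proof}

\subsection{Elements of the unipotent radical}
Let $\cS=\cN\cap\Sym^2P$, a $\Q$-vector space. Let $\Delta\subset\GL(P)$ be the image of the stabiliser of $P$ in $\Gamma$. Let $\fh\subset\mathfrak{sl}(P)$ be the Lie algebra over $\Q$ generated by the nilpotent $D$ with $1+D\in\Delta$. The group $\Delta$ normalises $\fh$ and preserves $\cS$. Since $(1+D)^j$ acts polynomially in $j$, the space $\cS$ is an $\fh$-module.

We call a line $Ke\subset P$ \emph{split} if $ew\in\cS$ for some $w\in P\setminus Ke$. Such an element is a relation in the sense of \cite{SV}: it acts trivially on $e^\perp/Ke$, but not on $e^\perp$.

\begin{lemma}\label{tangent}
Given infinitely many centres of transvections of $\Gamma$ in $P$, infinitely many of them are split.
\end{lemma}

\begin{proof}
Let $A_j=\beta_jy_j^2\in\cS$ have pairwise distinct centres. Regard $\cS$ as an affine space over $\Q$. Passing to a subsequence, we may assume that the Zariski closure $\mathcal V$ of the $A_j$ is geometrically irreducible.

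The natural $K$-linear map $\cS\otimes_\Q K\to\Sym^2P$ sends $\mathcal V$ into the cone of elements of rank at most one. Taking centres gives a non-constant rational map from $\mathcal V$ to the projective line of $P$. On a non-empty open subset, $\mathcal V$ is smooth and the differential of this map is non-zero. This subset contains infinitely many $A_j$.

At such a point the tangent space of $\mathcal V$ is defined over $\Q$. It therefore contains some $A\in\cS$ which is not killed by the differential. The tangent space of the cone at $A_j$ is $y_jP$, so $A=y_jw$ with $w\in P$. Since the differential does not kill $A$, we have $w\notin Ky_j$.
\end{proof}

\begin{lemma}\label{conjugate}
Let $1+Z\in\Gamma$ be a transvection crossing $P$ with axis $Ke$. Let $w\in P\setminus Ke$ with $ew\in\cS$. Then $D:t\mapsto\la t,Zw\ra e$ is a non-zero nilpotent element of $\fh$.
\end{lemma}

\begin{proof}
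For some $m\geq1$ we have $1+m\,ew\in\Gamma$. Its conjugate by $1+Z$ is $1+m\,e(w+Zw)$, which preserves $P$ and restricts to $1+mD$. If $Z=\beta z^2$, then $D(t)=2\beta\la w,z\ra\la t,z\ra e$, and $\la w,z\ra\neq0=\la e,z\ra$.
\end{proof}

\begin{lemma}\label{form}
Under hypothesis {\rm(a)}, there are a subfield $F\subset K$, an $F$-form $P_F$ of $P$ and $\lambda\in K^\times$ such that
\[
\fh=\mathfrak{sl}(P_F),\qquad \cS=\lambda\,\Sym^2P_F .
\]
If $1+Z\in\Gamma$ is a transvection crossing $P$ whose axis is split, then $AZ$ preserves $P_F$ for every $A\in\cS$.
\end{lemma}

\begin{proof}
By Lemmas \ref{tangent} and \ref{conjugate}, $\fh$ contains two non-zero nilpotents with different images. In a suitable basis they are $E_{12}$ and $\kappa E_{21}$. Let $B,C,H$ be the sets of $r\in K$ such that $\fh$ contains $rE_{12}$, $rE_{21}$, $r(E_{11}-E_{22})$ respectively. Taking brackets,
\[
BC\subset H,\qquad HB\subset B,\qquad HC\subset C .
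\]
As $1\in B$ and $\kappa\in C$, we get $C\subset H\subset B$ and $\kappa B\subset H$. Comparing dimensions over $\Q$ gives $H=B$. So $F=B$ is a field, and $C=F$. Applying $(\mathrm{ad}\,E_{12})^2$ and $(\mathrm{ad}\,\kappa E_{21})^2$ to an element of $\fh$ shows that its off-diagonal entries lie in $F$. Hence $\fh=\mathfrak{sl}_2(F)$.

The image of $\fh$ generates the algebra $\End_F(\Sym^2P_F)$. Therefore $\cS=L\otimes_F\Sym^2P_F$ for a non-zero $F$-subspace $L\subset K$.

Let $Z=\beta z^2$ have split axis $Ke$. At least one such $Z$ exists. By Lemma \ref{conjugate}, $Ke$ is the image of a nilpotent element of $\mathfrak{sl}(P_F)$, so we may assume $P_F=Fe+Fq$. For $l\in L\setminus\{0\}$, apply Lemma \ref{conjugate} to $w=lq$. It gives $l\beta\la q,z\ra^2\in F$. Hence $L=F\lambda$ is one dimensional.

For $t,u,v\in P_F$ and $A=\lambda\,uv$ we have
\[
AZt=2\lambda\beta\la t,z\ra\big(\la z,u\ra v+\la z,v\ra u\big).
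\]
Each of the three pairings lies in $F\la q,z\ra$. So $AZt\in P_F$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
We check that the axes in (b) are split. A line meeting $P_F\setminus\{0\}$ is split, by Lemma \ref{form}. This covers the centres of transvections, since an element of rank one in $\lambda\,\Sym^2P_F$ has an $F$-rational centre.

Next let $Ke$ be an eigenline of a non-scalar $\delta\in\Delta$, and suppose that it is not $F$-rational. As $\delta$ normalises $\mathfrak{sl}(P_F)$, it lies in $K^\times\GL(P_F)$ by the Skolem--Noether theorem. So in a basis $q_1,q_2$ of $P_F$ we may take $e=q_1+rq_2$, with $r$ quadratic over $F$. Let $r'\in K$ be the conjugate of $r$. Then $\lambda\,e(q_1+r'q_2)\in\cS$, and $Ke$ is split.

By Lemma \ref{form}, $A(Z_1+\dots+Z_m)$ preserves $P_F$. Its characteristic polynomial on $P$ thus has coefficients in $F$, and (b) gives $F=K$. Hence $\cS=\Sym^2P$, and Lemma \ref{fullplane} applies. \qed

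\section{Proof of Theorem \ref{mainth}}\label{mainthproof}

\subsection{Some generalities}

\begin{lemma}\label{approx}
Let $X\in\tM$, let $\eta>0$, and fix a direction on $X$. There is a horizontally periodic $X'\in\tM$ whose horizontal core curves are realised on $X$ by pairwise disjoint cylinders, such that:
\begin{itemize}
\item[(i)] these cylinders cover all of $X$ except for area at most $\eta$;
\item[(ii)] they make angles less than $\eta$ with the given direction;
\item[(iii)] their core curves meet no saddle connection of $X$ in the given direction.
\end{itemize}
The cylinders of any one class of $X'$ are parallel on $X$, with coherent orientations.
\end{lemma}

\begin{proof}
We may assume that the direction is horizontal. By (R5) and local finiteness, there are $t_j\in\R$ and $g_j\in\Lambda$ such that $g_ju_{t_j}X$ converges to a horizontally periodic $X_\infty\in\tM$. We take $X'=g_j^{-1}X_\infty$ with $j$ large.

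The cylinders of $X_\infty$ persist on $g_ju_{t_j}X$, and their holonomies and heights converge. They are disjoint, because two cylinders which cross have non-zero algebraic intersection. This gives (i).

The vertical part of the holonomy of such a cylinder tends to $0$, and it is the same on $X$ as on $u_{t_j}X$. Only finitely many cylinders of $X$ have bounded circumference. So for large $j$ the cylinder on $X$ is either horizontal or very long, which gives (ii).

A horizontal saddle connection of $X$ has the same length on $u_{t_j}X$. It is too short to cross a cylinder whose height is bounded below and whose direction tends to the horizontal. This gives (iii). The last assertion holds because the periods of $X$ lie in $T\otimes\C$.
\end{proof}

\begin{lemma}\label{periodic}
Let $X\in\tM$. If the annihilator in $T$ of the horizontal saddle connections of $X$ is isotropic, then $X$ is horizontally periodic.
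\end{lemma}

\begin{proof}
Let $\cC$ be a class of the surface $X'$ of Lemma \ref{approx}, applied to the horizontal direction. The annihilator contains $\Im X$, and by (iii) it contains $\sigma_\cC$. So $\la\Im X,\sigma_\cC\ra=0$, and the cylinders of $\cC$ are horizontal on $X$. Now let $\eta\to0$ in (i).
\end{proof}

We need a way to deform a surface when some heights cease to be positive. Let $X\in\tM$ be horizontally periodic, with no vertical saddle connection. Let $I$ be the union of the central circles of a non-empty set of horizontal cylinders. By (R6), every vertical ray issuing from $\Sigma$ reaches $I$. We call its initial segment, up to $I$, a \emph{prong}. The prongs and $I$ cut $X$ into rectangles, and each vertical side consists of two prongs.

For a prong $\pi$ and $v=\sum v_a\gamma_a^*\in\Tw(X)$, define $\ell_\pi(v)$ as follows. Add the $v_a$ over the cylinders which $\pi$ crosses completely, with multiplicity, and add $v_a/2$ for the cylinder in which $\pi$ ends. Thus $\ell_\pi(\Im X)$ is the length of $\pi$. The two vertical sides of a rectangle give the same linear form, because they do so on the open set of $v$ with positive coefficients.

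Suppose that all $\ell_\pi(v)$ are positive. Give the prongs these lengths, and keep the widths and the gluing of the rectangles. The result is a surface $X[v]$ with periods $\Re X+iv$. The admissible $v$ form a convex set, so $X[v]\in\tM$. The circles of $I$ remain closed horizontal leaves. The marked horizontal foliation of $X[v]$ depends on $v$ and on the gluing pattern, but not on the widths.

Call a horizontally periodic $X\in\tM$ \emph{binary} if $\Tw(X)$ and $p(\Tw(X))$ both have dimension two.

\begin{lemma}\label{binary}
Binary surfaces exist. A binary surface has exactly two classes $\cX,\cY$, and $x=\sigma_\cX$, $y=\sigma_\cY$ form a basis of its twist space.
\end{lemma}

\begin{proof}
Let $X$ be horizontally periodic. Apply (R4) to the surfaces $X(\Re X,v)$. It shows that $\Tw(X)$ is the direct sum, over the classes $\cC$, of the subspaces supported on $\cC$. The image under $p$ of such a summand is the line $\R p(\sigma_\cC)$, and different classes give different lines. The second assertion follows.

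By (R4) we may take $X$ with at least two classes. After a generic change of $\Re X$, it has no vertical saddle connection. In each of two summands choose a non-zero vector with non-negative coefficients and minimal support; call these $x$ and $y$. By minimality, every vector of $\Tw(X)$ supported on the union of the two supports lies in $\R x+\R y$. Let $I$ consist of the central circles of the cylinders in this union. Then $X[x+y]$ is horizontally periodic with exactly these cylinders, so it is binary.
\end{proof}

From now on we fix a binary surface $X$ and put
\[
E=\Tw(X),\qquad P=p(E),\qquad \xi_1=\Re X .
\]
The plane $P$ is isotropic and defined over $K$. We identify lines in $E$ with their images in $P$.

\begin{lemma}\label{centreaxis}
Let $X'$ be a binary surface with twist space $E$ and class vectors $x,y$. Then $\R x$ is the axis of a transvection in $\Gamma$ crossing $P$.
\end{lemma}

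\begin{proof}
Choose $v\in T$ with $\la v,x\ra=0\neq\la v,y\ra$, and add a small multiple of $v$ to $\Im X'$. On the new surface the cylinders of $\cX$ are horizontal, and those of $\cY$ have a common non-zero slope.

Apply Lemma \ref{approx} to the horizontal direction, with $\eta$ small. Some cylinder, in a class $\cZ$, meets a cylinder of $\cY$ and has a different direction. All intersections of $\cZ$ with $\cY$ have the same sign, so $\la y,\sigma_\cZ\ra\neq0$. By (iii), $\la x,\sigma_\cZ\ra=0$. A twist of $\cZ$ gives the required transvection.
\end{proof}

\subsection{Short saddle connections}
Consider the cone of $u\in T/E$ which are non-negative on all horizontal saddle connections of $X$. It is polyhedral, contains no line, and has $\xi_1$ in its interior. So it is generated by its extreme rays, and each horizontal saddle connection is positive on some extreme ray.

Let $\xi\in T$ represent an extreme ray, and put $T_0=E+\R\xi$. Call a horizontal saddle connection $s$ \emph{short} if $\xi(s)=0$, and \emph{long} otherwise. Extremality says that $T_0$ is the annihilator in $T$ of the short ones. In particular $T_0$ is defined over $K$. As $\xi$ is positive on some core curve, the form $\la\xi,\cdot\,\ra$ is non-zero on $E$. Its kernel $\R e\subset E$ is the null line of the three dimensional space $T_0$.

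A binary surface $X'$ is \emph{adapted} to $\xi$ if the following hold:
\begin{itemize}
\item $\Tw(X')=E$;
\item for all small $\ep>0$, the class $\xi+\ep\xi_1$ is positive on every horizontal saddle connection of $X'$;
\item the annihilator in $T$ of the short horizontal saddle connections of $X'$ is $T_0$.
\end{itemize}
The surface $X$ itself is adapted.

\begin{lemma}\label{cross}
Let $X'$ be adapted, and let $s$ be a long saddle connection of $X'$. There is a class $\cZ$, of some horizontally periodic surface in $\tM$, with the following properties.
\begin{itemize}
\item[(i)] The core curves of $\cZ$ avoid the short saddle connections of $X'$. One of them crosses $s$ and both horizontal cylinders adjacent to $s$.
\item[(ii)] The numbers $\gamma_a^*(\gamma_b)$, for $a$ a horizontal cylinder of $X'$ and $b\in\cZ$, are all $\geq0$ or all $\leq0$.
\item[(iii)] The twists of $\cZ$ cross $P$, and their axis is $\R e$.
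\end{itemize}
\end{lemma}

\begin{proof}
Put $\sigma=\Im X'$. Triangulate the cylinders of $X'(\xi+\ep\xi_1,\sigma)$, in the same way for all $\ep$, by triangles with one horizontal side. Now replace the imaginary part by $\sigma+\theta\ep\xi_1$, where $\theta>0$.

A triangle with a short side $s'$ has area $\frac12\ep\,\xi_1(s')(h-\theta c)$, where $h>0$ and $c$ are independent of $\ep$ and $\theta$. Fix $\theta$ so small that these areas are positive. The other triangles converge to non-degenerate triangles as $\ep\to0$. So for small $\ep$ we obtain a surface $X''\in\tM$.

On $X''$ the short saddle connections have slope $\theta$, and the long ones have slope $O(\ep)$. A cylinder $a$ with $\xi(\gamma_a)>0$ persists, with slope $O(\ep)$ and height $h_a+O(\ep)$. Hence, for small $\ep$, there is a disc about the midpoint of $s$ such that every line of slope close to $\theta$ through the disc crosses $s$ and enters both adjacent cylinders.

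Apply Lemma \ref{approx} to $X''$ in the direction of slope $\theta$, with $\eta$ small. Let $\cZ$ be the class of a cylinder meeting the disc. Then (i) holds. If $\xi(\gamma_a)>0$, the curves of $\cZ$ cross $\gamma_a$ with a fixed sign, by the comparison of slopes. If $\xi(\gamma_a)=0$, then $\gamma_a$ is homologous to a sum of short saddle connections and the intersection numbers vanish. This proves (ii).

By (i), $\sigma_\cZ\in T_0$, so $\sigma_\cZ$ is orthogonal to $e$. By (i) and (ii), $\la\sigma,\sigma_\cZ\ra\neq0$. This proves (iii).
\end{proof}

\subsection{Infinitely many transvections in one plane}
Let $X'$ be adapted, with class vectors $x,y$. We call it \emph{proper} if $\la\xi,x\ra>0$ and $\la\xi,y\ra>0$. In that case we may let the short saddle connections shrink to points while all the cylinders survive. More precisely, for $u\in\xi+E$, give the cylinders the circumferences and twists prescribed by $u$, and glue them along the long saddle connections only. The result is a finite union $Y$ of translation surfaces with marked points.

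\begin{lemma}\label{over}
Let $X'$ be adapted and proper, with class vectors $x,y$ in either order. There is an adapted surface whose class vectors are a positive multiple of $x$ and a vector $y'$, such that the line $\R x$ strictly separates $y'$ from $y$.
\end{lemma}

\begin{proof}
Put $\sigma=x+y$ and $u_\ep=\xi+\ep\xi_1+t\sigma$. Choose $t$ so that $u_\ep(\alpha)\neq0$ whenever $\alpha\in H_1(S,\Sigma;\Z)$, $\sigma(\alpha)\neq0$ and $\ep\in\{0,1,\frac12,\frac13,\dots\}$. For small $\ep>0$ in this set, let $X_\ep=X'(u_\ep,\sigma)$. Let $Y$ be the surface defined by $u_0$. None of these surfaces has a vertical saddle connection.

Every component of $Y$ contains a cylinder of $\cX$. To see this, apply Lemma \ref{cross} to a long saddle connection $s$ in that component. The axis $\R e$ differs from $\R x$, so $\la x,\sigma_\cZ\ra\neq0$. Thus every core curve of $\cZ$ crosses a cylinder of $\cX$. The one which crosses $s$ avoids the short saddle connections, so it stays in the given component.

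Let $I$ be the union of the central circles of $\cX$. By (R6), each vertical ray issuing from a marked point of $Y$ reaches $I$, and it meets no marked point on the way. The prongs of $X_\ep$ converge to these segments. So for small $\ep$ the prongs cross a bounded number of cylinders, and they do not cross any short saddle connection. Passing to a sequence $\ep\to0$, we may assume that the gluing pattern of the rectangles is constant.

There is therefore an $r<0$, independent of $\ep$, such that $\ell_\pi(x+ry)>0$ for all prongs $\pi$. We choose it so that every integral homology class killed by $x+ry$ is killed by $E$. Put $X''_\ep=X_\ep[x+ry]$.

A short saddle connection of $X'$ runs across a single rectangle and is killed by $E$. It is therefore still a horizontal saddle connection on $X''_\ep$. The circles of $I$ are closed horizontal leaves of $X''_\ep$, so they are homologous to sums of horizontal saddle connections. Consequently the annihilator in $T$ of the horizontal saddle connections of $X''_\ep$ lies in $T_0\cap x^\perp=E$. It contains $E$ by the choice of $r$. By Lemma \ref{periodic}, $X''_\ep$ is horizontally periodic, and it is binary with twist space $E$.

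The horizontal foliation of $X''_\ep$ does not depend on $\ep$. So $\xi+\ep\xi_1$ is positive on its horizontal saddle connections for a sequence $\ep\to0$, and hence for all small $\ep$. Its short saddle connections include those of $X'$, and all of them vanish on $T_0$. Thus $X''_\ep$ is adapted.

The class containing the circles of $I$ has vector $cx$ with $c>0$. The other class vector is $y'=(1-c)x+ry$, and $r<0$.
\end{proof}

\begin{lemma}\label{infinite}
If $X$ is proper for $\xi$, there are infinitely many adapted proper surfaces $X_j$, with class vectors $y_j$ spanning pairwise distinct lines.
\end{lemma}

\begin{proof}
A class vector $v$ of an adapted surface satisfies $\la\xi,v\ra\geq0$. If equality holds, then $\la\xi_1,v\ra>0$.

Rescale the class vectors with $\la\xi,v\ra>0$ so that they lie on the affine line $\{v\in E:\la\xi,v\ra=1\}$, which is parallel to $e$. Starting from $X$ and applying Lemma \ref{over} repeatedly, we can move strictly monotonically along this line in either direction. The process in the direction $\pm e$ can stop only at a surface which is not proper, and then $\pm e$ is a positive multiple of a class vector. This forces $\la\xi_1,\pm e\ra>0$, which cannot hold for both signs. So one of the two processes is infinite.
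\end{proof}

\subsection{The stabiliser of the null line}
Call a multicurve on $S\setminus\Sigma$ \emph{pinched} if all its components can be made arbitrarily short at the same time, in the hyperbolic metrics of the punctured surfaces $X'\setminus\Sigma$ with $X'\in\tM$.

\begin{lemma}\label{finite}
The pinched multicurves form finitely many $\Lambda$-orbits.
\end{lemma}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be the subgroup of level $3$. By (R3), $M=\tM/\Lambda'$ is a smooth quasi-projective variety with a morphism to the moduli space of pointed curves. Choose a smooth compactification $\overline M$, with normal crossing boundary, on which this morphism extends to the Deligne--Mumford compactification.

Each point of $\overline M$ has a neighbourhood $U$ with $U\cap M$ connected, and a number $\eta_U>0$, with the following property. On the surfaces of $U\cap M$, the vanishing cycles are shorter than $\eta_U$ and all other simple closed geodesics are longer than $2\eta_U$. So the finite set of curves shorter than $\eta_U$ is constant on each component of the preimage of $U\cap M$ in $\tM$. These components are permuted transitively by $\Lambda'$.

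Finitely many $U$ cover $\overline M$, and every pinched multicurve is contained in one of the resulting finite sets of curves.
\end{proof}

\begin{lemma}\label{eigenline}
If $X$ is proper for $\xi$, then $\R e$ is an eigenline of an element of $\Gamma$ which preserves $P$ and is not scalar on $P$.
\end{lemma}

\begin{proof}
Take the surfaces $X_j$ of Lemma \ref{infinite}. Let $G_j$ be the graph formed by the short saddle connections of $X_j$. Let $\mu_j$ consist of the boundary curves of a regular neighbourhood of $G_j$, together with the horizontal core curves of $X_j$.

The multicurve $\mu_j$ is pinched. Indeed, consider $X_j(\xi+\ep\xi_1,r\Im X_j)$. The moduli of the cylinders are large when $r$ is large. For fixed $r$ and $\ep\to0$, the boundary curves become small circles about marked points of the limit $Y$. They are then the cores of annuli of arbitrarily large modulus.

Equip $\mu_j$ with two further data: the set of complementary components which contain $G_j$, and one core curve in the class of $y_j$. The first determines $T_0$, as the annihilator in $T$ of the homology of these components relative to $\Sigma$. The second determines the line $\R p(y_j)$.

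By Lemma \ref{finite}, some $g\in\Lambda$ carries the data for an index $i$ to the data for an index $j\neq i$. Then $g$ preserves $T_0$, and hence its null line $\R e$. It also maps $\R p(y_i)$ to $\R p(y_j)$. As $p(e)$ spans $P$ together with either of these lines, $g$ preserves $P$, and it is not scalar there.
\end{proof}

\subsection{Proof of Theorem \ref{mainth}}
We verify the hypotheses of Theorem \ref{criterion} for the plane $P$. Zariski density is (R2).

Since $S$ is connected, some horizontal saddle connection of $X$ has $\cX$ on one side and $\cY$ on the other. If $\xi$ is an extreme ray which is positive on it, then $X$ is proper for $\xi$. Lemmas \ref{infinite}, \ref{twist} and \ref{centreaxis} now give (a).

We turn to (b). For each horizontal saddle connection $s$ of $X$, choose an extreme ray $\xi$ with $\xi(s)>0$. Let $Z_s$ be a twist of the class $\cZ_s$ given by Lemma \ref{cross}. Its axis is the null line $\R e$ attached to $\xi$. If $X$ is not proper for $\xi$, this line is $\R x$ or $\R y$, the centre of a transvection. Otherwise Lemma \ref{eigenline} applies to it.

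Let $A$ be the sum of a twist of $\cX$ and a twist of $\cY$. Then $1+A$ comes from $\Lambda$, and $A$ induces an element of $\Sym^2P$. Put $B=-A\sum_sZ_s$. This operator preserves $E$. It also preserves the space $H$ spanned by the $\gamma_a^*$, where $a$ runs over the horizontal cylinders of $X$. We have
\[
B\gamma_a^*=\sum_{a'}n_{a'}\Big(\sum_s\sum_{b\in\cZ_s}n_b\,\gamma_a^*(\gamma_b)\,\gamma_{a'}^*(\gamma_b)\Big)\gamma_{a'}^* .
\]
By Lemma \ref{cross}, this integer matrix is non-negative, and its entry for $(a,a')$ is positive whenever $a$ and $a'$ are adjacent. The matrix is therefore irreducible, and its Perron--Frobenius eigenvalue $\mu$ is simple. The positive left eigenvector does not vanish on $x+y\in E$. So $\mu$ is an eigenvalue of $B$ on $E$.

Suppose that the coefficients of the characteristic polynomial of $B$ on $E$ lie in a proper subfield of $K$. Choose an embedding $\rho:K\to\C$, other than the inclusion, which fixes this subfield. Then $\mu$ is also an eigenvalue of $B$ on the conjugate plane $E^\rho\subset H\otimes\C$. As $\mu$ is simple, $E\otimes\C$ and $E^\rho$ share a non-zero vector. But $p$ is injective on $E\otimes\C$, and $(V\otimes\C)\cap V^\rho=0$ by (R1). This contradiction proves (b). By Theorem \ref{criterion}, $\Gamma$ is arithmetic.

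It remains to treat the action on $T$. The elements of $\Lambda$ which act trivially on $V$ give a subgroup of $\Hom_K(V,R)$. Its $\Q$-span is stable under $\Gamma$. Since $\Gamma$ is arithmetic, it spans $\End_K(V)$ over $\Q$. So this $\Q$-span is $\Hom_K(V,R')$ for a $K$-subspace $R'\subset R$, and we must show that $R'=R$.

The action of $\Lambda$ on $T/R'$ factors through $\Gamma$. The first cohomology of an arithmetic subgroup of $\Sp_{2k}(K)$, $k\geq2$, vanishes in every finite dimensional representation over $\Q$ (\cite[\S16]{BMS}, \cite[Chapter IX]{Ma}). Hence $R/R'$ has an invariant complement $T_1/R'$ in $T/R'$, and $\Lambda$ acts trivially on $T/T_1\cong R/R'$.

It follows that $N(T)\subset T_1$ for every twist $N$. By Lemma \ref{twist}, $\Im X'\in T_1$ for every horizontally periodic $X'\in\tM$. The map $\tM\to T/T_1$ given by $X'\mapsto\Im X'$ is continuous, and it is invariant under $\Lambda$ and under the horocycle flow. By (R5) it vanishes identically. Thus $T_1=T$ and $R'=R$. This completes the proof of Theorem \ref{mainth}. \qed

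\section{Remarks}

\begin{remark}
The hypothesis on the rank cannot be dropped. For a Teichm\"uller curve, $\Gamma$ is discrete in $\SL_2(\R)$, whereas no subgroup of finite index in $\SL_2(\mathcal O_K)$ is discrete there when $K\neq\Q$. For the remaining orbit closures of rank one, those with $R\neq0$, our argument gives nothing, since $V$ contains no isotropic plane.
\end{remark}

\begin{remark}
As $K$ has a real embedding, the congruence subgroup property \cite{BMS} shows that $\Gamma$ is a congruence subgroup when $k\geq2$. The proof gives no bound on its level.
\end{remark}

\begin{remark}
Theorem \ref{mainth} describes the monodromy on $T$ and on its Galois conjugates. It makes no assertion about the other summands of $H^1(S)$, on which the twist of a class of cylinders need not act as a transvection.
\end{remark}

\begin{thebibliography}{BDGGS}

\bibitem[AC]{AC} N. A'Campo, Tresses, monodromie et le groupe symplectique, Comment. Math. Helv. 54 (1979).

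\bibitem[AEM]{AEM} A. Avila, A. Eskin and M. M\"oller, Symplectic and isometric $\SL(2,\R)$-invariant subbundles of the Hodge bundle, J. Reine Angew. Math. 732 (2017).

\bibitem[AMY]{AMY} A. Avila, C. Matheus and J.-C. Yoccoz, Zorich conjecture for hyperelliptic Rauzy--Veech groups, Math. Ann. 370 (2018).

\bibitem[AW]{AW} P. Apisa and A. Wright, High rank invariant subvarieties, Ann. of Math. 198 (2023).

\bibitem[BDGGS]{BDGGS} M. Bell, V. Delecroix, V. Gadre, R. Guti\'errez-Romo and S. Schleimer, The flow group of rooted abelian or quadratic differentials, preprint (2021).

\bibitem[BK+]{BK} E. Bonnafoux, M. Kany, P. Kattler, C. Matheus, R. Ni\~no, M. Sedano-Mendoza, F. Valdez and G. Weitze-Schmith\"usen, Arithmeticity of the Kontsevich--Zorich monodromies of certain families of square-tiled surfaces, preprint (2022).

\bibitem[BMS]{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$, Publ. Math. IH\'ES 33 (1967).

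\bibitem[CS]{CS} A. Calderon and N. Salter, Framed mapping class groups and the monodromy of strata of abelian differentials, J. Eur. Math. Soc. 25 (2023).

\bibitem[EFW]{EFW} A. Eskin, S. Filip and A. Wright, The algebraic hull of the Kontsevich--Zorich cocycle, Ann. of Math. 188 (2018).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space, Ann. of Math. 182 (2015).

\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, Billiards, quadrilaterals and moduli spaces, J. Amer. Math. Soc. 33 (2020).

\bibitem[F1]{F1} S. Filip, Splitting mixed Hodge structures over affine invariant manifolds, Ann. of Math. 183 (2016).

\bibitem[F2]{F2} S. Filip, Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle, Duke Math. J. 166 (2017).

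\bibitem[GR1]{GR} R. Guti\'errez-Romo, Classification of Rauzy--Veech groups: proof of the Zorich conjecture, Invent. Math. 215 (2019).

\bibitem[GR2]{GR2} R. Guti\'errez-Romo, Simplicity of the Lyapunov spectra of certain quadratic differentials, preprint (2017).

\bibitem[GS]{GS} P. Griffiths and W. Schmid, Recent developments in Hodge theory, in: Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), Oxford Univ. Press, 1975.

\bibitem[HM]{HM} P. Hubert and C. Matheus, An origami of genus 3 with arithmetic Kontsevich--Zorich monodromy, Math. Proc. Cambridge Philos. Soc. 169 (2020).

\bibitem[HW]{HW} W. P. Hooper and B. Weiss, Rel leaves of the Arnoux--Yoccoz surfaces, Selecta Math. 24 (2018).

\bibitem[Ke]{Ke} M. Keane, Interval exchange transformations, Math. Z. 141 (1975).

\bibitem[Ma]{Ma} G. A. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.

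\bibitem[Mc]{Mc} C. McMullen, Billiards and Teichm\"uller curves on Hilbert modular surfaces, J. Amer. Math. Soc. 16 (2003).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, Cubic curves and totally geodesic subvarieties of moduli space, Ann. of Math. 185 (2017).

\bibitem[Sa]{Sa} P. Sarnak, Notes on thin matrix groups, in: Thin groups and superstrong approximation, MSRI Publ. 61, 2014.

\bibitem[SV]{SV} S. Singh and T. N. Venkataramana, Arithmeticity of certain symplectic hypergeometric groups, Duke Math. J. 163 (2014).

\bibitem[SW]{SW} J. Smillie and B. Weiss, Minimal sets for flows on moduli space, Israel J. Math. 142 (2004).

\bibitem[Ti]{Ti} J. Tits, Syst\`emes g\'en\'erateurs de groupes de congruence, C. R. Acad. Sci. Paris S\'er. A 283 (1976).

\bibitem[Ve]{Ve} T. N. Venkataramana, On Zariski dense subgroups of arithmetic groups, J. Algebra 108 (1987).

\bibitem[W1]{W1} A. Wright, The field of definition of affine invariant submanifolds of the moduli space of abelian differentials, Geom. Topol. 18 (2014).

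\bibitem[W2]{W2} A. Wright, Cylinder deformations in orbit closures of translation surfaces, Geom. Topol. 19 (2015).

\bibitem[Zo]{Zo} A. Zorich, How do the leaves of a closed 1-form wind around a surface?, in: Pseudoperiodic topology, Amer. Math. Soc. Transl. Ser. 2, 197, 1999.

\end{thebibliography}

\end{document}
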